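\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\up}[1]{\lceil #1\rceil}
\newcommand{\down}[1]{\lfloor #1\rfloor}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem*{notation}{Notation}

\title{A uniform polarization of the moduli spaces of stable maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents
\setcounter{section}{-1}

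\section{Introduction}

\begin{say}
On the moduli space of stable curves, consider the classes $\lambda_m=\det f_*\omega^{m}$ and $\kappa=f_*(c_1(\omega)^2)$. The following is classical, see \cite{CH}:
\begin{enumerate}
\item $\kappa$ is ample and $\lambda_1$ is nef,
\item $\lambda_m=\lambda_1+\binom m2\kappa$,
\item consequently, $\lambda_m$ is ample for all $m\ge2$ and in every genus.
\end{enumerate}
\end{say}

\begin{say}
In higher dimension, Viehweg \cite[1.11]{Vie} proved the analog of (3) on the open moduli space of canonically polarized manifolds: $\lambda_m$ is ample whenever $m\ge2$ and the $m$-th plurigenus is nonzero.

On the compact spaces less is known. Building on Koll\'ar \cite{K90}, Alexeev \cite[4.2]{Al} proved that his moduli space of stable maps from surface pairs to a projective scheme $W$ is projective, by showing that a bundle of the type $\lambda_m$ is ample for large and divisible $m$. Projectivity has since been extended to all dimensions by Fujino \cite{F18} and Kov\'acs--Patakfalvi \cite{KP}; see also \cite{K23}, and \cite{DR} for maps. Patakfalvi and Xu \cite{PX} proved the analog of (1) for stable pairs. In these results on $\lambda_m$, the number $m$ is a large multiple of the Cartier indices of all the varieties parameterized. So it depends on the volume, and it is unbounded as the volume varies.
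\end{say}

\begin{say}
The purpose of this paper is to remove that dependence. For a family $f$ of $n$-dimensional stable maps $g:(X,B)\to W$, put
\[
\Lambda=K+B+(2n+1)g^*\cO(1),\qquad
\lambda_m=\det f_*\cO(m\Lambda),\qquad
\kappa=f_*(\Lambda^{n+1}).
\]
For $n=2$, $\Lambda$ is the divisor used in \cite{Al}. We call $m\ge2$ \emph{admissible} if $mB$ is integral. If $B$ is reduced, every $m\ge2$ is admissible. We do not ask that $m\Lambda$ be Cartier.
\end{say}

\begin{main}\label{A}
Fix $n$ and a set $I\subset[0,1]\cap\Q$ satisfying the descending chain condition. There is an integer $C=C(n,I)$ with the following property. On every complete moduli space of $n$-dimensional stable maps with coefficients in $I$, for any target and any volume, $\lambda_m$ is ample for all admissible $m>C$. Moreover, for these $m$,
\[
(m-C)^{n+1}\kappa\ \le\ (n+1)!\,\lambda_m\ \le\ (m+C)^{n+1}\kappa,
\]
in the sense that both differences are nef.
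\end{main}

\begin{main}\label{B}
Consider a connected complete moduli space of stable maps from surfaces with reduced boundary, and let $v=\Lambda^2$.
\begin{enumerate}
\item If $v\ge1/462$, then $\lambda_m$ is ample for all $m\ge90$, and Theorem \ref{A} holds with $C=269$.
\item For any $v$ and all $m\ge118$, $\lambda_m$ is ample provided that $h^0(m\Lambda)\ne0$.
\end{enumerate}
\end{main}

The assumption in (1) holds for smoothable surfaces. It also holds as soon as one of the surfaces is non-normal, has $B\neq0$, or has a nonconstant map. Part (2) extends Viehweg's theorem to the compactification for $m\ge118$. One would like to have it for all $m\ge2$, as for curves, but this is false.

\begin{main}\label{Cc}
In each of the following cases, the closure of some moduli space of canonically polarized $n$-dimensional manifolds with $h^0(mK)\neq0$ contains a complete curve on which $\lambda_m$ has degree zero:
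\begin{enumerate}
\item $n=2$ and $m=2,3,4,6$,
\item $n\ge4$ is even and $2\le m\le n/2$.
\end{enumerate}
\end{main}

In particular, the constant in Theorem \ref{A} has to depend on the dimension, even for smoothable varieties.

\begin{say}
The closest earlier work on uniform bounds is that of Codogni, Tasin and Viviani \cite{CTV}. They bound $\lambda_m$ from above by multiples of $\kappa$. Ampleness needs the opposite inequality, which to our knowledge is new.

Several of our tools are borrowed. The use of Harder--Narasimhan filtrations goes back to Xiao \cite{Xi}; for their use in estimating Hilbert functions from above see Chen \cite{Ch}. Counting sections by successive restrictions is in the spirit of Koll\'ar--Matsusaka \cite{KM}. The constant $C$ comes from the effective birationality theorem of Hacon, McKernan and Xu \cite{HMX}, and the numbers in Theorem \ref{B} come from the volume bounds of \cite{LS,LL}.
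\end{say}

\begin{notation}
We work over $\C$. The letter $T$ denotes a smooth connected projective curve. A modification is a birational morphism from a smooth projective variety, and we often use the same letter for a divisor and its pullback. Roundings are applied to actual $\Q$-divisors, with $K$ represented by an integral divisor. We abbreviate (semi-)log canonical to (s)lc, Kawamata log terminal to klt, and simple normal crossing to snc.
\end{notation}

\section{Overview}

\begin{say}
The usual proof of projectivity recovers a variety from its equations in the embedding by $|m\Lambda|$, and then applies Koll\'ar's Ampleness Lemma. For a fixed $m$ no such embedding is available. Instead, we compare the degrees of $\lambda_m$ and $\kappa$ on an arbitrary curve in the moduli space.
\end{say}

\begin{say}
The comparison has three steps.
\begin{enumerate}
\item The bundle $f_*\cO(m\Lambda)$ is nef, and it lies between two bundles that come from the normalization of the total space. This lets us treat the components one at a time.
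\item The degree of a nef bundle is the integral of the ranks of its Harder--Narasimhan pieces. The number $\Lambda^{n+1}$ is a similar integral of volumes on a general fiber.
\item The two integrands are compared by a pair of Riemann--Roch type inequalities, whose only error term is $n$ times a big base point free divisor.
\end{enumerate}
The last step is birational in nature. Therefore, it needs only a generically finite pluricanonical map, and such a map exists in a degree independent of the volume.
\end{say}

\begin{say}
For small $m$, a component of a stable variety may carry no $m$-canonical forms vanishing on the double locus. If such a component moves while the rest of the variety stays fixed, then $\lambda_m$ does not detect the motion. This is the source of the examples in Theorem \ref{Cc}.
\end{say}

\section{The objects}

\begin{defn}
Let $W\subset\PP$ be a projective scheme. An $n$-dimensional \emph{stable map} is a morphism $g:(X,B)\to W$ such that
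\begin{enumerate}
\item $X$ is connected, projective and of pure dimension $n\ge1$,
\item $B$ is an effective $\Q$-divisor and $(X,B)$ is slc,
\item $K_X+B$ is $g$-ample.
\end{enumerate}
We put $H=g^*\cO(1)$, $\Lambda=K_X+B+(2n+1)H$ and $v=\Lambda^n$.
\end{defn}

By the bound on the length of extremal rays, applied on the normalization, $K_X+B+2nH$ is nef. Since $K_X+B+cH$ is ample for $c\gg0$, the divisor $\Lambda$ is ample; cf.\ \cite[2.23]{Al}.

\begin{defn}
A \emph{family} over a reduced base $S$ is a projective locally stable morphism $f:(\cX,\cB=\sum b_j\cB_j)\to S$ in the sense of \cite{K23}, with a morphism $g:\cX\to W$, such that all fibers are stable maps. In particular, $f$ is flat and
\[
\Lambda=K_{\cX/S}+\cB+(2n+1)H
\]
is $\Q$-Cartier. The family has \emph{coefficients in $I$} if all its fibers do. It is \emph{finite} if each isomorphism class of stable maps occurs at only finitely many points of $S$. An integer $m\ge2$ is \emph{admissible} if all $mb_j$ are integers.
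\end{defn}

\begin{say}\label{known}
We use the following known results.
\begin{enumerate}
\item For admissible $m$, the reflexive sheaf $\cO_\cX(m\Lambda)$ is flat over $S$ and commutes with base change. Over a curve $T$, local stability means that $(\cX,\cB+\cX_t)$ is slc for all $t$, and it is preserved by base change and fiber products. The moduli spaces of stable pairs are separated and proper. See \cite[2.3, 2.79, Chapters 4 and 8]{K23}.
\item If $(X,B)$ is projective and slc, $L$ is a $\Q$-Cartier integral divisor with no component in the double locus, and $L-K_X-B$ is ample, then $H^i(X,\cO(L))=0$ for $i>0$ \cite{F14}.
\item If $(\cX,\Delta)$ is projective and slc, all components of $\cX$ dominate $T$, and $k(K_{\cX/T}+\Delta)$ is Cartier and relatively generated, then its direct image on $T$ is nef \cite[1.11]{F18}.
\item If $Y$ is smooth and projective, $f:Y\to T$ is surjective, $\Gamma$ is an snc boundary and $k\Gamma$ is integral, then $f_*\cO(k(K_{Y/T}+\Gamma))$ is nef \cite[4.13]{Ca}, \cite{F17}.
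\item For $f$ as in (4), let $M\sim_\Q\Gamma+A$ be a Cartier divisor, where $A$ is nef and big, $\Gamma\ge0$, and $\Gamma$ is klt on a general fiber. Then $f_*\cO(K_{Y/T}+M)$ is nef. See \cite[Chapter 2]{Vie}, \cite{Ho}.
\item If $I$ satisfies the descending chain condition, there is an integer $a=a(n,I)>0$ such that $|\down{a(K_X+\Delta)}|$ is birational for every projective lc pair of dimension $n$ with $K_X+\Delta$ big and coefficients in $I\cup\{1\}$ \cite[1.3]{HMX}.
\end{enumerate}
\end{say}

\begin{defn}
For admissible $m$, the sheaf $E_m=f_*\cO_\cX(m\Lambda)$ is locally free and commutes with base change, by (1) and (2). We set $\lambda_m=\det E_m$. We denote by $\kappa$ the Deligne pairing of $n+1$ copies of $\Lambda$. It is a $\Q$-line bundle, and its degree on a curve is $\Lambda^{n+1}$.
\end{defn}

\begin{say}
A complete coarse moduli space has a finite cover that carries a finite family \cite[2.7]{K90}, and powers of $\lambda_m$ and $\kappa$ descend to the reduced moduli space. Nefness and ampleness can be checked on the cover. So we work with finite families over proper bases, and the results do not depend on the scheme structure given to the moduli space. No smoothability is assumed.

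The polarization in \cite[4.2]{Al} has additional factors, the determinants of the restrictions of $E_m$ to the $\cB_j$. They are nef, and we will not need them.
\end{say}

\begin{say}\label{setup}
Consider a family over a curve $T$. A finite base change multiplies all degrees by the same number, so we may assume that the irreducible components of $\cX$ have geometrically irreducible generic fibers. Let $D$ be the pullback of a general hypersurface of degree $2n+1$. Then $(\cX,\cB+D)$ is slc.

Let $\coprod(\cY_i,\Delta_i)$ be its normalization, with the conductor included in $\Delta_i$. Each $(\cY_i,\Delta_i)$ is lc, and we represent the pullback of $\Lambda$ by $\Lambda_i=K_{\cY_i/T}+\Delta_i$. For admissible $m$, put
\[
U_i=f_*\cO_{\cY_i}\bigl(K_{\cY_i/T}+\up{(m-1)\Lambda_i}\bigr),\qquad
V_i=f_*\cO_{\cY_i}(m\Lambda_i).
\]
\end{say}

\begin{lem}\label{nef}
The divisor $\Lambda$ and the bundle $E_m$ are nef, and there are inclusions
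\[
\bigoplus U_i\subset E_m\subset\bigoplus V_i .
\]
\end{lem}

\begin{proof}
For large divisible $k$, the line bundle $\cO(k\Lambda)$ is a quotient of the pullback of its direct image, which is nef by \ref{known}(3). So $\Lambda$ is nef.

For reduced $\cB$, the nefness of $E_m$ follows from \cite[1.10]{F18}. In general we use Viehweg's fiber product trick. Let $\cX^{(r)}$ be the $r$-fold fiber power over $T$, and let $\cB^{(r)},\Lambda^{(r)},H^{(r)}$ be the sums of the pullbacks. The pair $(\cX^{(r)},\cB^{(r)})$ is slc. By \ref{known}(1), $\cO(m\Lambda^{(r)})$ is the exterior tensor power of $\cO(m\Lambda)$, so its direct image is $E_m^{\otimes r}$. For every divisor $A$ of positive degree on $T$, the divisor
\[
(m-1)\Lambda^{(r)}+(2n+1)H^{(r)}+f^*A
\]
is ample. Hence \ref{known}(2) gives $H^1(T,E_m^{\otimes r}(K_T+A))=0$. It follows that $E_m^{\otimes r}(K_T+2t)$ is globally generated for all $r$, where $t\in T$ is a point. So $E_m$ is nef.

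The second inclusion is the pullback of sections. For the first, note that
\[
K_{\cY_i/T}+\up{(m-1)\Lambda_i}=m\Lambda_i-\down{\Delta_i}.
\]
Sections of this divisor vanish on the conductor. Therefore, they descend to $\cX$ in codimension one, and then everywhere by the $S_2$ property.
\end{proof}

\section{Ranks and degrees of direct images}

\begin{say}\label{product}
Let $Y$ be smooth and projective of dimension $d$, let $N$ be a big $\mathbb R$-divisor, and let $G\not\equiv0$ be nef. The positive intersection number of \cite{BFJ} is
\[
\langle N^{d-1}\rangle\cdot G=\sup A^{d-1}\cdot G,
\]
where $A$ runs over the nef classes on modifications of $Y$ with $N-A$ pseudo-effective. If $N$ is a $\Q$-divisor, it is enough to take nef and big $\Q$-divisors $A\le N$. We set this number equal to zero if $N$ is not big.

By \cite[Theorem A]{BFJ}, the derivative of the volume at a big $N$ in the direction $G$ is $d\langle N^{d-1}\rangle\cdot G$. Thus
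\begin{equation}\label{integral}
\vol(N)=d\int_0^\infty\langle(N-tG)^{d-1}\rangle\cdot G\;dt .
\end{equation}
The integrand is non-increasing in $t$.
\end{say}

\begin{lem}\label{count}
Let $F$ be a smooth projective variety of dimension $n\ge1$, and let $G$ be a big and base point free divisor.
\begin{enumerate}
\item For every big $\Q$-divisor $N$, one has $n!\,h^0(K_F+\up N+nG)\ge\vol(N)$.
\item For every base point free divisor $M$, one has $n!\,h^0(M)\le(M+nG)^n$.
\end{enumerate}
\end{lem}

\begin{proof}
For $n=1$ both statements follow from Riemann--Roch. Let $n\ge2$ and use induction. We may replace $F$ by a modification; in (1) this can only decrease the left side. For a smooth irreducible $Z\in|G|$ and an integral divisor $Q$, we have
\[
h^0(Q)=\sum_{j\ge0}\rho_j,
\]
where $\rho_j$ is the rank of the restriction of $H^0(F,Q-jZ)$ to $Z$.

(1) Fix $\varepsilon>0$. There are finitely many integers $j\ge0$ with $N-jG$ big. After a modification, for each of them there is a nef and big $\Q$-divisor $A_j\le N-jG$ with
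\[
A_j^{n-1}\cdot G\ge\langle(N-jG)^{n-1}\rangle\cdot G-\varepsilon,
\]
and all these divisors are supported on one snc divisor. Now choose $Z\in|G|$ general, and let $Q=K_F+\up N+nG$.

The divisor $Q-jZ$ is linearly equivalent to the sum of
\[
K_F+Z+\up{A_j}+(n-1)G
\]
and an effective divisor not containing $Z$. By Kawamata--Viehweg vanishing, all sections of the displayed divisor on $Z$ lift to $F$. By induction,
\[
\rho_j\ge h^0\bigl(Z,K_Z+\up{A_j|_Z}+(n-1)G|_Z\bigr)\ge\frac{A_j^{n-1}\cdot G}{(n-1)!}.
\]
Sum over $j$ and let $\varepsilon\to0$. Since the integrand in \eqref{integral} is non-increasing, the sum of its values at the integers $j\ge0$ is at least its integral. This proves (1).

(2) After a modification, for each $j\geq0$ with $|M-jG|\ne\emptyset$ the moving part $M_j$ of this system is free. Take $Q=M$ and $Z$ general. By induction,
\[
(n-1)!\,\rho_j\le(n-1)!\,h^0(Z,M_j|_Z)\le\bigl(M_j+(n-1)G\bigr)^{n-1}\cdot G .
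\]
The divisor $M_j+(n-1)G$ is nef and big. For $t\in[j,j+1]$, subtracting it from $M+nG-tG$ leaves a pseudo-effective class. So the right side is at most $\langle(M+nG-tG)^{n-1}\rangle\cdot G$. Integrate over $[j,j+1]$, sum over $j$, and apply \eqref{integral}.
\end{proof}

\begin{say}
For a vector bundle $E$ on $T$, let $E^{\ge s}$ be the part of its Harder--Narasimhan filtration with slopes at least $s$, and put
\[
\deg_+E=\int_0^\infty\rk E^{\ge s}\,ds .
\]
This is additive on direct sums. An inclusion $E'\subset E$ maps $E'^{\ge s}$ into $E^{\ge s}$, so $\deg_+E'\le\deg_+E$. For nef $E$ we have $\deg_+E=\deg E$. Hence Lemma \ref{nef} gives
\begin{equation}\label{sandwich}
\sum\deg_+U_i\le\deg\lambda_m\le\sum\deg_+V_i,\qquad
\deg\kappa=\sum\vol(\Lambda_i).
\end{equation}
\end{say}

\begin{lem}\label{slope}
Let $Y$ be smooth and projective, and let $f:Y\to T$ be a surjection with connected general fiber $F$. Let $M\sim_\Q\Gamma+A+sF$ be a Cartier divisor, where $s\in\Q$, $A$ is nef and big, $\Gamma\ge0$, and $\Gamma$ is klt on a general fiber. Then all Harder--Narasimhan slopes of $f_*\cO(K_{Y/T}+M)$ are at least $s$.
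\end{lem}

\begin{proof}
Take a cover $T'\to T$ of degree $e$ with $es\in\mathbb Z$, branched over general points. Then $Y\times_TT'$ is smooth, the direct image pulls back to the direct image, and its slopes are multiplied by $e$. After a twist by a line bundle of degree $-es$, it is nef by \ref{known}(5).
\end{proof}

\begin{say}
The next theorem is the main estimate. It needs neither stability of the special fibers nor nefness.
\end{say}

\begin{thm}\label{estimate}
Let $(\cY,\Delta)$ be a projective lc pair of dimension $n+1$ with rational coefficients, let $f:\cY\to T$ be a surjection with connected fibers, and put $\Lambda=K_{\cY/T}+\Delta$. Suppose that on a general fiber the complete linear system of $\down{a\Lambda}$ gives a generically finite map. For $m>na+1$, put
\[
U=f_*\cO\bigl(K_{\cY/T}+\up{(m-1)\Lambda}\bigr),\qquad V=f_*\cO(\down{m\Lambda}).
\]
Then
\begin{align*}
(n+1)!\,\deg_+U&\ge(m-1-na)^{n+1}\vol(\Lambda),\\
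(n+1)!\,\deg_+V&\le(m+na)^{n+1}\vol(\Lambda).
\end{align*}
\end{thm}

\begin{proof}
Let $Y\to\cY$ be a log resolution, let $P=K_{Y/T}+\Delta_Y$ be the pullback of $\Lambda$, and let $F$ be a general fiber of $Y\to T$. We will replace $Y$ by higher models as needed. On each of them,
\[
f_*\cO_Y(\down{mP})=V,\qquad f_*\cO_Y\bigl(K_{Y/T}+\up{(m-1)P}\bigr)\subset U .
\]

The negative part of $\Delta_Y$ is exceptional. So, if $\Delta_Y^+$ is the positive part, then
\[
f_*\cO(\down{aP})=f_*\cO\bigl(aK_{Y/T}+\down{a\Delta_Y^+}\bigr).
\]
This bundle is nef by \ref{known}(4). We may assume that the subsheaf of $\cO(\down{aP})$ which it generates is invertible, equal to $\cO(G)$. Then $G\le aP$, the divisor $G$ is nef on $Y$, and $G|_F$ is big and base point free.

Put $\varphi(t)=\langle(P-tF)^n\rangle\cdot F$. By \eqref{integral},
\begin{equation}\label{phi}
\vol(\Lambda)=(n+1)\int_0^\infty\varphi(t)\,dt .
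\end{equation}

\emph{The lower bound.} Let $b=m-1-na$, and take a rational $t\ge0$ with $P-tF$ big. On a higher model, let $A\le P-tF$ be a nef and big $\Q$-divisor, and put
\[
N=bA+nG+btF\le(m-1)P .
\]
We may assume that all these divisors are supported on one snc divisor. Consider the subsheaf $U'=f_*\cO(K_{Y/T}+\up N)$ of $U$. By Lemma \ref{slope} with $\Gamma=\up N-N$, its slopes are at least $bt$. By Lemma \ref{count}(1) on a general fiber, its rank is at least $b^n(A^n\cdot F)/n!$. Taking the supremum over $A$, we get
\[
\rk U^{\ge bt}\ge b^n\varphi(t)/n! .
\]
Both sides are monotone in $t$, so this holds for almost all real $t\geq0$. Now integrate and use \eqref{phi}.

\emph{The upper bound.} Let $c=m+na$, and take $s>0$ with $V^{\ge s}\ne0$. On a higher model, $V^{\ge s}$ generates an invertible sheaf $\cO(M)$ with $M\le mP$. Since the slopes of $V^{\ge s}$ are at least $s$, the class $M-sF$ is nef. By Lemma \ref{count}(2),
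\[
n!\,\rk V^{\ge s}\le n!\,h^0(F,M|_F)\le(M+nG)^n\cdot F .
\]
For $0\le t<s/c$, put $A=(M+nG)/c-tF$. It is the sum of a nef class that is big on $F$ and a positive multiple of $F$, so it is nef and big. Also $A\le P-tF$. Therefore, $(M+nG)^n\cdot F\le c^n\varphi(t)$. Letting $t\to s/c$, we obtain
\[
n!\,\rk V^{\ge s}\le c^n\varphi(s/c)
\]
for almost all $s$. Integrate again and use \eqref{phi}.
\end{proof}

\section{Uniform projectivity of the moduli spaces}

\begin{say}
By \cite{PX}, $\kappa$ is ample on the moduli spaces of stable pairs. We first carry this over to maps. The comparison of two families in the proof is the minimality property of stable families found by Wang and Xu \cite{WX}.
\end{say}

\begin{lem}\label{kappa}
For a finite family over a proper base, $\kappa$ is ample.
\end{lem}

\begin{proof}
By Lemma \ref{nef}, $\kappa$ is nef. By the Nakai--Moishezon criterion \cite[3.11]{K90}, it suffices to show that $\kappa$ is big on every smooth projective variety $S$ that is generically finite over a subvariety of the base. We may replace $S$ by an alteration.

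Suppose that $g$ is constant on the general fiber. Then it is constant on all fibers, and $g=h\circ f$ for some $h:S\to W$. If $\kappa_0$ is the class of the family of stable pairs $(\cX,\cB)$, then
\[
\kappa\equiv\kappa_0+(n+1)(2n+1)v\,h^*\cO(1).
\]
This is the pullback of an ample class under a generically finite map, so it is big.

Now suppose that $g$ is not constant on the fibers. Choose general linear forms $\ell_1,\dots,\ell_r$ on $\PP$, where $r\geq 2n+1$ is so large that they lie on no quadric in the space of linear forms. Put
\[
\cD=\frac{2n+1}r\sum g^*(\ell_j=0).
\]
Over a dense open $S^0\subset S$, $(\cX,\cB+\cD)$ is a family of stable pairs.

We claim that its moduli map is generically finite. The boundary of a given pair splits into $B$ and the divisors $g^*(\ell_j=0)$ in only finitely many ways. So it is enough to see that these divisors determine $g$. If $g$ and $g'$ give the same divisors, then $g^*\cO(1)\simeq g'^*\cO(1)$, and $g^*\ell_j$ and $g'^*\ell_j$ are proportional. The quadratic map $\ell\mapsto g^*\ell\wedge g'^*\ell$ vanishes at all $\ell_j$, hence identically. The linear map $g^*$ has rank at least 2, so $g'^*$ is a scalar multiple of it, and $g=g'$.

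After an alteration, the family over $S^0$ extends to a family of stable pairs over $S$. Its class $\kappa'$ is big by \cite{PX}. We will show that $\deg_T\kappa\ge\deg_T\kappa'$ for every curve $T\to S$ meeting $S^0$. Then $\kappa-\kappa'$ is pseudo-effective by \cite{BDPP}, and $\kappa$ is big.

Over $T$, let $(\cY,\Delta)$ be a normalized component of $(\cX,\cB+\cD)$, and let $(\cY',\Delta')$ be the corresponding component of the stable family. On a common resolution, let $P$ and $P'$ be the pullbacks of $K_{\cY/T}+\Delta$ and $K_{\cY'/T}+\Delta'$. The divisor $R=P-P'$ is vertical, and $-R$ is nef over $\cY$. Since $(\cY',\Delta'+\cY'_t)$ is lc for all $t$, vertical divisors have coefficient at most 0 in the crepant pullback of $\Delta'$. Since $\Delta\ge0$, the pushforward of $R$ to $\cY$ is effective. The negativity lemma gives $R\ge0$, and so
\[
P^{n+1}-P'^{n+1}=R\cdot\sum_{j=0}^nP^jP'^{n-j}\ge0 .
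\]
Summing over the components finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take $a=a(n,I)$ from \ref{known}(6) and put $C=na+1$. Pull the family back to a curve $T$, and use the notation of \ref{setup}. The general fiber of $(\cY_i,\Delta_i)$ is an lc pair with ample log canonical divisor and coefficients in $I\cup\{1\}$. So Theorem \ref{estimate} applies to each $\cY_i$. Together with \eqref{sandwich}, it gives
\[
(m-C)^{n+1}\deg\kappa\le(n+1)!\deg\lambda_m\le(m+C)^{n+1}\deg\kappa .
\]
Thus both differences are nef. For a finite family over a proper base, $(n+1)!\,\lambda_m$ is then the sum of a nef class and the ample class $(m-C)^{n+1}\kappa$. Hence it is ample.
\end{proof}

\begin{say}
For ampleness alone, one section on each component is enough. Let $F$ be a log resolution of a normalized component of a stable map. Write the pullback of $\Lambda$ as $P=K_F+\Delta_F$, with $\Delta_F$ the crepant pullback of the boundary, as in \ref{setup}.
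\end{say}

\begin{thm}\label{criterion}
Consider a finite family over a proper base $S$, and let $m$ be admissible. Suppose that
\[
H^0\bigl(F,K_F+\up{(m-1)P}\bigr)\ne0
\]
for every log resolution $F$ of every normalized component of every fiber. Then $\lambda_m$ is ample.
\end{thm}

\begin{proof}
We may assume that $S$ is connected, so that $v$ is constant. Spread out log resolutions of the geometric generic fibers and use Noetherian induction. This gives positive integers $r,d$ such that every normalized component of every geometric fiber has a log resolution $F$ on which $rP$ is integral and $P\cdot A^{n-1}\le d$ for some very ample $A$. Put $\delta=1/(2rd)$ and $k=m-1$.

Let $T\to S$ be a curve. After a base change, each $\cY_i$ has a resolution $Y$ whose general fiber $F$ is as above. Let $P$ also denote the pullback of $\Lambda_i$ to $Y$, and suppose that $P^{n+1}>0$. Since $P^n\cdot F\le v$, Siu's inequality shows that $P-tF$ is big for
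\[
t=\frac{P^{n+1}}{(n+2)v}.
\]
Choose an effective $R\sim_\Q P-tF$. Then
\[
\up{kP}\sim_\Q\Gamma+(k-\delta)P+\delta tF,\qquad\Gamma=\up{kP}-kP+\delta R .
\]

On a general fiber, $R$ has multiplicity at most $d$ at every point, so $R/(2d)$ is klt. Also $\up{kP}-kP\le(1-1/r)\Sigma$ there, for a reduced snc divisor $\Sigma$. Hence $\Gamma|_F$ is bounded by a convex combination of the lc boundary $\Sigma$ and the klt boundary $R/(2d)$, with weight $1/r$ on the latter. So it is klt.

By Lemma \ref{slope}, the subsheaf $f_*\cO(K_{Y/T}+\up{kP})$ of $U_i$ has slopes at least $\delta t$. It is nonzero by assumption, so $\deg_+U_i\ge\delta t$. By \eqref{sandwich}, the class
\[
\lambda_m-\frac{\delta}{(n+2)v}\,\kappa
\]
is nef. Now apply Lemma \ref{kappa}.
\end{proof}

\begin{say}
For surfaces, the required sections come from a bound on Seshadri constants.
\end{say}

\begin{lem}\label{seshadri}
Let $(X,\Delta)$ be a projective lc surface with $\Delta$ reduced and $K_X+\Delta$ ample, and let $u=(K_X+\Delta)^2$. Let $P$ be the pullback of $K_X+\Delta$ to a log resolution $F$. Then the Seshadri constant of $P$ at a very general point $x$ is at least
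\[
\sigma(u)=\frac1{1+\sqrt{1+4/u}} .
\]
Consequently, $|K_F+\up{kP}|$ is nonempty if $k\sigma(u)>2$, and it gives a generically finite map if $k\sigma(u)>3$.
\end{lem}

\begin{proof}
Let $Z$ be an irreducible curve of multiplicity $\mu\geq1$ at $x$. By \cite{EL}, $Z^2\ge\mu(\mu-1)$. If $Z^2>0$, then $Z^2\ge\mu^2/2$, and the Hodge index theorem gives
\[
P\cdot Z\ge\mu\sqrt{u/2}\ge\mu\,\sigma(u).
\]

Suppose that $Z^2=0$. Then $\mu=1$, and $Z$ moves in a covering family of disjoint curves. So it is a general fiber of a fibration $h:F\to T$. Put $\xi=P\cdot Z$, and let $\Gamma$ be the sum of the strict transform of $\Delta$ and all exceptional curves.

The degree of $K_F+\Gamma$ on $Z$ is a positive integer, so $3(K_F+\Gamma)|_Z$ is base point free. By \ref{known}(4), the bundle $h_*\cO(3(K_{F/T}+\Gamma))$ is nef. The subsheaf that it generates defines a nef $\Q$-divisor $M\le K_{F/T}+\Gamma$ with $M\cdot Z\ge1$. Since $\deg K_T\ge-2$, we have $P\cdot M\le u+2\xi$.

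For nef classes the Hodge index theorem gives $P^2\,(M\cdot Z)\le2(P\cdot M)(P\cdot Z)$; to see this, apply the Cauchy--Schwarz inequality to the projections of $M$ and $Z$ to $P^\perp$. Therefore, $u\le2\xi(u+2\xi)$, which is equivalent to $\xi\ge\sigma(u)$.

Finally, blow up $x$, with exceptional curve $E$. If $k\sigma(u)>j$, then $kP-jE$ is nef and big. By Kawamata--Viehweg vanishing, $K_F+\up{kP}$ then generates $(j-2)$-jets at $x$. Take $j=2$ and $j=3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We use two bounds for a projective lc surface $(X,\Delta)$ with reduced boundary and ample $K_X+\Delta$:
\begin{itemize}
\item if $\Delta\ne0$, then $(K_X+\Delta)^2\ge1/462$ \cite{LS};
\item if $\Delta=0$ and $X$ is not klt, then $K_X^2\ge1/825$ \cite{LL}.
\end{itemize}
The boundary of a normalized component of a fiber consists of $B$, the conductor and a general member of $g^*|\cO(5)|$. If it is zero, the component is the whole fiber. So every component has volume at least $\min(v,1/462)$.

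(1) We have $\sigma(1/462)=1/44$. If $m\ge90$, then $(m-1)/44>2$, and Theorem \ref{criterion} applies by Lemma \ref{seshadri}. Moreover, $133/44>3$, and the sections of $K_F+\up{133P}$ push forward to sections of $134(K_X+\Delta)$. So the proof of Theorem \ref{A} works with $a=134$, that is, with $C=269$.

(2) If $v\ge1/825$, we argue in the same way, using $117\,\sigma(1/825)>2$. If $v<1/825$, then every fiber is klt with zero boundary. In that case the coefficients of $\Delta_F$ are less than 1, so
\[
K_F+\up{(m-1)P}=\up{mP-\Delta_F}\ge\down{mP}.
\]
Hence $h^0(m\Lambda)\ne0$ implies the assumption of Theorem \ref{criterion}.
\end{proof}

\section{Failure of ampleness for small $m$}

\begin{say}
We fix positive weights $w=(w_0,\dots,w_n)$, an integer $r$, and weighted homogeneous polynomials $\phi,\psi$ of degrees $2r$ and $r$. For the two cases of Theorem \ref{Cc} they are:
\begin{enumerate}
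\item $n=2$, $\ r=5$, $\ w=(2,3,4)$, $\ \phi=x_0^5+x_1^2x_2+x_0x_2^2$, $\ \psi=x_0x_1$;
\item $n=2r-2$, $\ w=(1,\dots,1)$, $\ \phi=\sum x_i^{2r}$, $\ \psi=x_0\cdots x_{r-1}$.
\end{enumerate}
In both cases the $w_i$ are smaller than $r$ and prime to $r$, their sum is $2r-1$, and $\phi$ has an isolated singularity. Put
\[
Y_\beta=(\phi+\beta\psi y+y^2=0)\subset\PP(w,r),\qquad D=Y_\beta\cap(y=0).
\]
For general $\beta\in\C$, the hypersurface $Y_\beta$ is quasi-smooth, since $Y_0$ is. It has only finitely many points with nontrivial stabilizer. The divisor $D=(\phi=0)\subset\PP(w)$ is quasi-smooth and independent of $\beta$. By adjunction, $K_{Y_\beta}+D=\cO(1)$. Hence
\begin{equation}\label{nosections}
H^0\bigl(Y_\beta,m(K_{Y_\beta}+D)-D\bigr)=H^0\bigl(Y_\beta,\cO(m-r)\bigr)=0
\end{equation}
for all the values of $m$ in Theorem \ref{Cc}.
\end{say}

\begin{lem}\label{moves}
For general $\beta$, each isomorphism class occurs only finitely many times among the pairs $(Y_\beta,D)$.
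\end{lem}

\begin{proof}
The log canonical ring of $(Y_\beta,D)$ is $\C[x,y]/(\phi+\beta\psi y+y^2)$, and $(y)$ is the ideal of $D$. By degree considerations, an isomorphism between the pairs for $\beta$ and $\beta'$ is given by $y\mapsto cy$ and a graded automorphism $\tau$ of $\C[x]$. Comparing the equations, we find $\tau\phi=c^2\phi$ and $\beta\,\tau\psi=c\beta'\psi$. Thus
\[
\beta^2\,\tau(\psi^2/\phi)=\beta'^2\,\psi^2/\phi .
\]

The group of graded automorphisms preserving $\phi$ up to a scalar is finite modulo the grading torus. In case (2) this is the standard fact about the Fermat hypersurface. In case (1), the monomial $x_1^2x_2$ forces $\tau$ to be diagonal, and the three monomials of $\phi$ then impose two independent conditions. The grading torus fixes $\psi^2/\phi$, so only finitely many $\beta'$ are possible.
\end{proof}

\begin{lem}\label{smoothing}
There is a fixed stable pair $(Z,D)$ such that, for general $\beta$, the union $X_\beta=Z\cup_DY_\beta$ is a stable limit of canonically polarized manifolds with $p_g>0$.
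\end{lem}

\begin{proof}
Let $\mu_r$ act on $\mathbb A^{n+1}$ with weights $w$. The action is free away from the origin. Choose a projective compactification $Q$ of $\mathbb A^{n+1}/\mu_r$ that is smooth away from the image $o$ of the origin. Let $A$ be a sufficiently ample Cartier divisor on $Q$.

Choose sections $s_0,s_1,s_2$ of $\cO(A)$ whose terms of lowest weight at $o$, in a local trivialization, are $\phi,\psi,1$. By Bertini's theorem we may assume that $(s_0=0)$ is smooth away from $o$. Consider the hypersurface
\[
(s_0+\beta ts_1+t^2s_2=0)\subset Q\times\mathbb A^1_t ,
\]
and blow up $(o,0)$ with weights $(w/r,1)$.

Over $(\mathbb A^{n+1}/\mu_r)\times\mathbb A^1$, this blowup is the quotient of $(\mathbb A^{n+2}_{x,y}\setminus0)\times\mathbb A^1_z$ by $\C^*$ acting with weights $(w,r,-r)$. Here $t=yz$, and an invariant monomial of weight $jr$ in the original coordinates becomes the same monomial times $z^j$. So the strict transform has an equation
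\[
\phi+\beta\psi y+y^2+z(\cdots)=0 .
\]
Its central fiber is $X_\beta=Z\cup_DY_\beta$, where $Z$ is the strict transform of $(s_0=0)$ under the weighted blowup $\pi$ of $Q$. In particular, $Z$ does not depend on $\beta$.

As orbifolds, $Z$, $Y_\beta$ and $D$ are smooth. So the total space is a smooth orbifold along the central fiber, and this fiber is a reduced normal crossing divisor with finitely many orbifold points. Hence $X_\beta$ is slc, and the family is locally stable near $t=0$.

The class $K_{X_\beta}$ restricts to $\cO(1)$ on $Y_\beta$. On $Z$ it is the restriction of $\pi^*(K_Q+A)-\frac1rE$, where $E$ is the exceptional divisor of $\pi$. Both are ample, since $A$ is sufficiently ample. The nearby fibers miss $o$ and are smooth. Their canonical class is the restriction of $K_Q+A$, which is ample and globally generated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cc}]
After a finite base change, the family $X_\beta$ extends to a stable family $\cX\to T$ over a complete curve. By Lemmas \ref{moves} and \ref{smoothing}, its moduli map is nonconstant and lands in the closure of a moduli space of canonically polarized manifolds with $p_g>0$.

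One component of the normalization of $\cX$ is a family of stable pairs that is generically the constant family $(Z,D)$. By separatedness, it is $(Z,D)\times T$. Restriction to this component gives a homomorphism
\[
E_m\longrightarrow H^0\bigl(Z,m(K_Z+D)\bigr)\otimes\cO_T .
\]
On a general fiber, its kernel consists of the sections on $Y_\beta$ vanishing along $D$. By \eqref{nosections} there are none. So $E_m$ is a subsheaf of a trivial bundle, and $\deg E_m\le0$. Since $E_m$ is nef, $\deg\lambda_m=0$.
\end{proof}

\section{Related questions}

\begin{say}
The relative error $O(1/m)$ in Theorem \ref{A} cannot be improved in general. Already on a complete non-isotrivial family of smooth curves one has $2\lambda_m=(m^2-m+\frac16)\kappa$.
\end{say}

\begin{say}
We have not found the best constant for surfaces. Theorems \ref{B} and \ref{Cc} show only that the answer to the following question lies between 7 and 90.
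\end{say}

\begin{question}
What is the least $m_0$ such that $\lambda_m$ is ample on all moduli spaces of smoothable stable surfaces for all $m\ge m_0$?
\end{question}

\begin{say}
For $n\ge3$, our constant $C=na+1$ is as explicit as the birationality bound $a$ that one puts into it. Without smoothability it has to grow very fast. Esser, Totaro and Wang \cite{ETW} construct varieties of general type whose plurigenera vanish up to a degree that is doubly exponential in the dimension. The product of the canonical model of such a variety with a non-isotrivial family of stable curves has $E_m=0$ in that whole range.
\end{say}

\begin{say}
On the families of Section 5, $\lambda_m$ forgets the component $Y_\beta$. This suggests that for small $m$ it may define a contraction of the moduli space.
\end{say}

\begin{question}
Is $\lambda_m$ semiample for every admissible $m$?
\end{question}

\end{document}
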